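\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,mathtools,esint}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Img}{Im}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{\underline{#1}}\par\smallskip}

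\begin{document}

\title[Illposedness of multidimensional conservation laws]
{Multidimensional conservation laws are illposed in $BV$, and gas dynamics in $L^\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study systems of conservation laws with a strictly convex entropy in $d\geq 2$ space dimensions. In one dimension, the classical existence theories for weak solutions are set in $BV$ and in $L^\infty$. We show that neither has a multidimensional counterpart, even for short times and small data. For \emph{every} system whose flux Jacobians do not commute, a generic continuous datum in $W^{1,p}$, $p<2$, has no admissible solution of bounded variation in space-time. For the isentropic Euler equations, a generic continuous datum in $W^{1,p}$, $p<\infty$, has no admissible solution with bounded density. When $d\geq3$, there are such data arbitrarily close to a constant state in $C^1$.
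\end{abstract}

\maketitle

\section{Introduction}

\subsection{Systems of conservation laws}

The basic inviscid models of continuum physics, such as gas dynamics and the shallow water equations, are systems of the form
\begin{equation}\label{eq:CL}
\p_t u+\sum_{i=1}^d\p_iF_i(u)=0 .
\end{equation}
The unknown takes values in an open convex set $\cO\subset\RR^n$, the fluxes $F_i$ are smooth, and we write $A_i=DF_i$. We always assume that there is a strictly convex entropy, that is, a smooth function $\eta:\cO\to\RR$ such that
\begin{equation}\label{eq:entropy}
D^2\eta \ \text{ is positive definite and each }\ D^2\eta\,A_i\ \text{ is symmetric.}
\end{equation}

The main example is the isentropic Euler system
\begin{equation}\label{eq:Euler}
\p_t\rho+\Div(\rho v)=0,\qquad \p_t(\rho v)+\Div(\rho v\otimes v)+\frac1\gamma\nabla\rho^\gamma=0,
\end{equation}
with a fixed $\gamma>1$. Here $u=(\rho,\rho v)$, $\cO=\{\rho>0\}$, and $\eta=\frac12\rho|v|^2+\frac{\rho^\gamma}{\gamma(\gamma-1)}$ is the energy density.

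\subsection{The Cauchy problem in \texorpdfstring{$BV$}{BV} and \texorpdfstring{$L^\infty$}{L-infinity}}

When $d=1$, weak solutions can be constructed in two classes. Data of small total variation for a strictly hyperbolic system have global solutions of bounded variation, by the theorems of Glimm \cite{Glimm} and Bianchini and Bressan \cite{BB}. Bounded data for \eqref{eq:Euler} have global bounded solutions, by the work of DiPerna \cite{DiP83} and its extensions \cite{LPT,LPS}. For a scalar equation, both classes are preserved in every dimension \cite{Volpert,Kruzkov}.

For systems with $d\geq2$ there is no comparable existence theory; see \cite{DafBook}. The known obstructions are of three kinds.
\begin{itemize}
\item \textbf{(Failure of linear estimates)} Brenner \cite{Brenner} proved that a linear symmetric system with constant coefficients is wellposed in $L^p$, $p\neq2$, only if its matrices commute. By linearizing at a constant state, Rauch \cite{Rauch} deduced that commutativity is also necessary for an estimate
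\begin{equation}\label{eq:rauch}
\|\nabla u(t)\|_{L^1}\leq\Phi\big(\|\nabla u(0)\|_{L^1}\big)
\end{equation}
with $\Phi(0)=0$ and $\Phi$ Lipschitz at $0$, and for the analogous estimates in $L^p$. This excludes a type of bound, but it does not produce a datum without a solution.

\item \textbf{(Transport effects)} For the Keyfitz--Kranzer system, which reduces to a scalar law and a transport equation, Bressan \cite{Bressan} gave an example of illposedness, and De Lellis \cite{DeLellis} proved blowup of the $BV$ norm. Transport also causes loss of regularity in three-dimensional shear flows \cite{BT}. These examples depend on a linearly degenerate field.

\item \textbf{(Implosion)} Solutions of the Euler equations can become unbounded in finite time. This goes back to Guderley \cite{Guderley}. Continuous imploding flows were constructed by Jenssen and Tsikkou \cite{JT}, and smooth ones by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}; see also \cite{BCG,CGSS}. These works do not consider data of small oscillation.
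\end{itemize}
We also mention the instantaneous formation of shocks from rough Sobolev data \cite{ACY} and the nonuniqueness of bounded entropy solutions \cite{CDK}. Neither of these phenomena excludes existence in $BV\cap L^\infty$.

\subsection{Motivation}

Our starting point is the work of Kiselev and Luo \cite{KL} on $\alpha$-SQG patches. They observed that the curvature of a patch is driven by a dispersive group that is unbounded on $L^p$ for $p\neq2$. By Wainger's example \cite{Wainger}, concentrated waves spread out and increase their $L^p$ norm when $p<2$, while focusing waves do so when $p>2$. They turned this linear fact into a nonexistence theorem: \emph{any} weak solution with suitable data leaves the initial regularity class at once.

The linearization of \eqref{eq:CL} is dispersive whenever its matrices do not commute, and $BV$ and $L^\infty$ lie on opposite sides of $p=2$. It is therefore natural to expect negative answers to the following questions which, to our knowledge, have remained open.
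\begin{center}
\emph{Do small data in $BV\cap L^\infty$ have a $BV$ solution, at least for a short time?}

\emph{Do small continuous data for \eqref{eq:Euler} have a bounded solution for a short time?}
\end{center}

\subsection{Main results}

We work on $\TT^d=(\RR/2\pi\ZZ)^d$. Since our results are negative, we use a weak admissibility condition, which is implied by the usual local entropy inequality.

\begin{definition}\label{def:sol}
Let $u_0:\TT^d\to\cO$ be continuous. An admissible solution on $[0,T]$ with data $u_0$ is a measurable function $u$, with values in a compact subset of $\cO$, such that
\[
\int_0^T\!\!\int_{\TT^d}\Big(u\cdot\p_t\phi+\sum_iF_i(u)\cdot\p_i\phi\Big)\,dx\,dt+\int_{\TT^d}u_0\cdot\phi(0)\,dx=0
\]
for all $\phi\in C_c^\infty([0,T)\times\TT^d;\RR^n)$, and $\int\eta(u(t))\,dx\leq\int\eta(u_0)\,dx$ for a.e.\ $t$.

For the Euler system \eqref{eq:Euler} we drop the restriction to a compact set and only require $\rho\geq0$. Vacuum and unbounded solutions are thus allowed.
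\end{definition}

Let $\cO_*\subset\cO$ be the open set of states at which the matrices $A_1,\dots,A_d$ do not all commute. For \eqref{eq:Euler} with $d\geq2$ we have $\cO_*=\cO$, because the acoustic speeds are not linear functions of the wave vector. For $1\leq p<\infty$ we set
\[
\cX_p=\{u_0\in W^{1,p}\cap C^0(\TT^d):\ u_0(\TT^d)\subset\cO_*\}.
\]
This is an open subset of a Banach space. A property holds for \emph{generic} data if it holds outside a countable union of nowhere dense sets. By Baire's theorem it then holds for a dense set of data, and in particular arbitrarily close to any constant state in $\cO_*$.

We denote by $|\nabla_xu|(Q)\in[0,\infty]$ the total variation of the spatial gradient of $u$ on an open space-time set $Q$.

\begin{theorem}\label{thm:BV}
Let $d\geq2$ and $1\leq p<2$. Every system \eqref{eq:CL}--\eqref{eq:entropy} with $\cO_*\neq\emptyset$ is strongly illposed in $BV$: for generic $u_0\in\cX_p$, every admissible solution with data $u_0$, on any interval $[0,T]$, satisfies
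\[
|\nabla_xu|\big((0,\delta)\times B\big)=\infty\qquad\text{for all $0<\delta\leq T$ and all balls $B\subset\TT^d$.}
\]
\end{theorem}

\begin{remark}\hfill
\begin{enumerate}
\item We assume neither strict hyperbolicity nor genuine nonlinearity, and we need no linearly degenerate field. The scalar case shows that noncommutativity cannot simply be omitted.
\item The solution fails to be in $L^1_tBV_x$, which is stronger than the failure of \eqref{eq:rauch} or of a bound in $L^\infty_tBV_x$. In particular, it is not a $BV$ function of $(t,x)$.
\item The growth of the variation involves neither shocks nor large amplitudes. It already occurs for smooth solutions that are uniformly close to a constant; see Proposition \ref{prop:inflBV}.
\end{enumerate}
\end{remark}

For the Euler system, boundedness fails as well, and it does so for much more regular data.

\begin{theorem}\label{thm:Linfty}
Let $d\geq2$, $\gamma>1$ and $1\leq p<\infty$. The Euler system \eqref{eq:Euler} is strongly illposed in $L^\infty$: for generic $u_0\in\cX_p$, every admissible solution with data $u_0$, on any interval $[0,T]$, satisfies
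\begin{equation}\label{eq:unbounded}
\|\rho\|_{L^\infty((0,\delta)\times B)}=\infty
\end{equation}
for all $0<\delta\leq T$ and all balls $B\subset\TT^d$.

If $d\geq3$, then every $C^1$ neighborhood of a constant state contains a $C^1$ datum such that every admissible solution satisfies \eqref{eq:unbounded} for all $0<\delta\leq T$ and all balls $B$ containing the origin.
\end{theorem}

\begin{remark}\hfill
\begin{enumerate}
\item Taking $p$ large gives data that are small in $C^{0,\kappa}$ for any prescribed $\kappa<1$. When $d=1$, all such data have global bounded solutions, and $C^1$ data have local classical solutions.
\item The theorems make no existence claim. They say that if an admissible solution exists, then it is not of bounded variation, respectively not bounded.
\item The only property of admissible solutions that we use is the stability statement in Lemma \ref{lem:ws}. The theorems therefore apply to any other notion of solution with that property.
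\end{enumerate}
\end{remark}

\subsection{Outline of the proof}

Weak-strong stability and Baire's theorem reduce both theorems to norm inflation for Lipschitz solutions near a constant state. As in \cite{KL}, the inflation comes from spreading in one case and from focusing in the other. In \cite{KL} the time interval is chosen so short that the nonlinear terms are errors. This is not possible for either of our theorems.

For Theorem \ref{thm:BV}, direct linearization requires $\int_0^T\|\nabla u\|_{L^\infty}dt\lesssim1$, and this condition already bounds the space-time variation on bounded sets. We must therefore follow the solution for a longer time. There are three steps.
\begin{enumerate}
\item We superpose $N$ plane waves of slope $\sigma$ whose wave vectors form an arithmetic progression. At time zero the gradient is concentrated like a Dirichlet kernel, and its $L^p$ norm is about $\sigma N^{1-1/p}$.
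\item Dispersion destroys the coherence of the phases, and the average size of the gradient becomes $\sigma N^{1/2}$. Since $p<2$, we can arrange that $\sigma N^{1-1/p}\ll1\ll\sigma N^{1/2}$.
\item For almost every progression, distinct waves have no quadratic resonances. In the high frequency limit each wave then interacts only with itself. The lifespan is determined by the small slope $\sigma$ of a single wave, although the total gradient is large.
\end{enumerate}

For Theorem \ref{thm:Linfty}, the solution must leave every compact set of states, so it cannot stay close to a fixed linearization. The linear model is an acoustic wave that focuses at a logarithmic rate. When $d=2$ it equals $-\ep\log(|t|+\sqrt{t^2-|x|^2})$ inside the backward cone, so its amplitude increases by $O(\ep)$ on each dyadic time scale. By the scaling symmetry of \eqref{eq:Euler}, one expects these increments to compound to the power law $|t|^{-\ep}$. We prove that there are exact self-similar solutions with this rate, and that their profiles tend to a \emph{constant} as $\ep\to0$. The main point is a bound on the derivative at the sonic point that is uniform in $\ep$.

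\subsection{Final remarks}

The restriction $p<2$ in Theorem \ref{thm:BV} is inherent to the mechanism, since linear symmetric systems preserve $H^1$. The theorem is also qualitative: we do not show that a definite fraction of a derivative is lost. Systems with commuting Jacobians are not covered.

Theorem \ref{thm:Linfty} uses the power law for the pressure. We do not know whether every system with $\cO_*=\cO$ has small continuous data for which no entropy solution stays in a compact set of states.

\subsection{Plan of the paper}
\begin{itemize}
\item Section \ref{sec:prelim} reduces the main theorems to norm inflation.
\item Section \ref{sec:disp} constructs the spreading waves for the linearized system.
\item Section \ref{sec:BV} transfers their growth to \eqref{eq:CL} and proves Theorem \ref{thm:BV}.
\item Section \ref{sec:Linfty} constructs small imploding flows and proves Theorem \ref{thm:Linfty}.
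\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $B_R$ for the open ball of radius $R$ about the origin, $\fint$ for an average, and $|\cdot|$ for the Euclidean norm of a vector or matrix. For $\xi\in\RR^d$ we set $A(u,\xi)=\sum_i\xi_iA_i(u)$. The characteristic speeds at $u$ are the eigenvalues of $A(u,\xi)$ with $|\xi|=1$. A Lipschitz solution is a Lipschitz function, with values in a compact subset of $\cO$, that satisfies \eqref{eq:CL} almost everywhere.

\subsection{Classical solutions}

We use the standard theory of symmetrizable hyperbolic systems \cite[Chapter 2]{Majda}, in $D$ spatial variables, some of which may be periodic.
\begin{itemize}
\item Data that differ from a constant state by an $H^\infty$ function have a unique local smooth solution. It persists as long as it stays in a compact set of states and the perturbation is bounded in $H^s$ for some $s>D/2+1$.
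\item On a fixed time interval, perturbations of a constant that are small enough in $H^s$ give solutions that exist on the whole interval and are comparably small.
\item Let $c_*$ exceed the absolute values of the characteristic speeds at $\bar u$. If two $C^1$ solutions with values close to $\bar u$ agree initially on the ball of radius $c_*t$ about $x$, then they agree at $(t,x)$.
\end{itemize}

\subsection{Weak-strong stability}

The next lemma is the relative entropy principle of Dafermos \cite{Daf79} and DiPerna \cite{DiP79}. See \cite{Wiedemann} for finite energy solutions of \eqref{eq:Euler}.

\begin{lemma}\label{lem:ws}
Let $w$ be a Lipschitz solution on $[0,T]\times\TT^d$. Let $u^\nu$ be admissible solutions on $[0,T]$ whose data converge uniformly to $w(0)$. Unless the system is \eqref{eq:Euler}, assume that all $u^\nu$ take values in the same compact subset of $\cO$. Then $u^\nu\to w$ in $L^1((0,T)\times\TT^d)$.
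\end{lemma}

\begin{proof}
Write $f(u|w)=f(u)-f(w)-Df(w)(u-w)$. We test the equation for $u^\nu-w$ with the Lipschitz function $D\eta(w)$. Using \eqref{eq:entropy}, the entropy inequality for $u^\nu$, and the conservation of $\int\eta(w)$, we obtain for a.e.\ $t$
\[
\int\eta(u^\nu|w)(t)\,dx\leq\int\eta(u_0^\nu|w(0))\,dx-\sum_i\int_0^t\!\!\int\p_i\big(D\eta(w)\big)\cdot F_i(u^\nu|w)\,dx\,dt' .
\]
On a compact convex set of states, $|F_i(u|w)|\lesssim\eta(u|w)$ by Taylor's formula. For \eqref{eq:Euler} this bound holds for all $u$. Indeed, let $w=(\bar\rho,\bar\rho\bar v)$ and $\pi(\rho)=\rho^\gamma/\gamma$. Then
\[
\eta(u|w)=\frac12\rho|v-\bar v|^2+\frac{\pi(\rho|\bar\rho)}{\gamma-1},
\]
the relative mass flux vanishes, and the relative momentum flux is $\rho(v-\bar v)\otimes(v-\bar v)+\pi(\rho|\bar\rho)I$.

By Gronwall's inequality, $\int\eta(u^\nu|w)\,dx\to0$ in $L^\infty(0,T)$. This suffices, since convexity gives $\eta(u|w)\gtrsim\min\{|u-w|^2,|u-w|\}$ for $w$ in a compact subset of $\cO$.
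\end{proof}

\subsection{From norm inflation to illposedness}

Let $\cN(u;Q)$ denote either $|\nabla_xu|(Q)$ or, for the Euler system, $\|\rho\|_{L^\infty(Q)}$. Both quantities increase with $Q$ and are lower semicontinuous under convergence in $L^1(Q)$.

\begin{definition}\label{def:infl}
Let $1\leq p\leq\infty$. We say that $\cN$ inflates from $W^{1,p}$ at $\bar u\in\cO$ if there are $R,T>0$ and Lipschitz solutions $w^\nu$ on $[0,T_\nu]\times\RR^d$, with $0<T_\nu\leq T$ and $w^\nu=\bar u$ for $|x|\geq R$, such that
\[
\|w^\nu(0)-\bar u\|_{W^{1,p}\cap L^\infty}\to0\qquad\text{and}\qquad\cN\big(w^\nu;(0,T_\nu)\times B_R\big)\to\infty .
\]
\end{definition}

For $p=\infty$ we use the following set of data, with the $C^1$ topology:
\[
\cX_\infty=\{u_0\in C^1(\TT^d):\ u_0(\TT^d)\subset\cO_*,\ \nabla u_0(0)=0\}.
\]
It is again an open subset of a Banach space.

\begin{lemma}\label{lem:baire}
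Suppose that $\cN$ inflates from $W^{1,p}$ at every state in $\cO_*$. Then for generic $u_0\in\cX_p$, every admissible solution on any $[0,T]$ satisfies $\cN(u;(0,\delta)\times B)=\infty$ for all $0<\delta\leq T$. Here $B$ is any ball if $p<\infty$, and any ball containing the origin if $p=\infty$.
\end{lemma}

\begin{proof}
It is enough to consider countably many balls, so we fix one ball $B$. Let $K_M$ be increasing compact subsets of $\cO$ whose interiors cover $\cO$. Let $\mathcal S_M\subset\cX_p$ be the set of data that have an admissible solution on $[0,1/M]$, with values in $K_M$, such that
\[
\cN\big(u;(0,1/M)\times B\big)\leq M .
\]
For \eqref{eq:Euler} we omit the condition on the values. We must show that each $\mathcal S_M$ is nowhere dense. Let $\mathcal G\subset\cX_p$ be open and nonempty.

\step{Step 1: Flattening the data.}

Let $\psi\in C_c^\infty(B_2)$ be equal to $1$ on $B_1$. For $f\in C^1$, the function
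\[
\psi\big((x-x_0)/h\big)\big(f(x)-f(x_0)\big)
\]
tends to zero as $h\to0$ in $W^{1,p}\cap C^0$ if $p<\infty$. It also tends to zero in $C^1$ if $\nabla f(x_0)=0$. Subtracting it from $f$ makes $f$ constant near $x_0$.

If $p<\infty$, we mollify an element of $\mathcal G$ and then flatten it at a point of $B$. If $p=\infty$, we flatten it at the origin and then mollify. In both cases we find a smooth $f\in\mathcal G$ that equals a constant $\bar u\in\cO_*$ on an open subset of $B$. By finite speed of propagation, the smooth solution $\tilde w$ with data $f$ equals $\bar u$ on $[0,T_0]\times B'$, for some $0<T_0\leq1/M$ and some ball $B'\subset B$. We may assume that $0\notin\overline{B'}$.

\step{Step 2: Inserting an inflating solution.}

Let $x'$ be the center of $B'$, and take $w^\nu,R,T$ from Definition \ref{def:infl}. Fix $\ell>0$ such that $\ell T\leq T_0$ and $\ell R$ is less than the radius of $B'$. On $[0,\ell T_\nu]\times\TT^d$, define
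\[
w(t,x)=w^\nu\Big(\frac t\ell,\frac{x-x'}\ell\Big)\ \text{ for }x\in B',\qquad w=\tilde w\ \text{ elsewhere}.
\]
Both expressions equal $\bar u$ near $\p B'$ inside $B'$, so $w$ is a Lipschitz solution. Its data is $f+g$, where $g$ has compact support in $B'$.

We fix $\nu$ so large that $\cN(w;(0,\ell T_\nu)\times B)>M$ and that $f+g_h\in\mathcal G$ for all sufficiently fine mollifications $g_h$ of $g$. This is possible because $\ell$ is fixed and mollification does not increase the norm of $g$.

\step{Step 3: Conclusion.}

By Lemma \ref{lem:ws} and the lower semicontinuity of $\cN$, the function $f+g$ is not a uniform limit of elements of $\mathcal S_M$. It therefore has an open $C^0$ neighborhood disjoint from $\mathcal S_M$. This neighborhood contains $f+g_h$ for small $h$. Its intersection with $\mathcal G$ is thus a nonempty open subset of $\cX_p$ that does not meet $\mathcal S_M$.
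\end{proof}

\section{Dispersive estimates for the linearized system}\label{sec:disp}

In this section and the next we fix $\bar u\in\cO_*$. After an affine change of the unknown, we may assume that $\bar u=0$ and $D^2\eta(0)=I$. We abbreviate $A_i=A_i(0)$ and $A(\xi)=A(0,\xi)$. These matrices are symmetric, and after relabeling the coordinates we have $A_1A_2\neq A_2A_1$. All wave vectors will lie in the plane $\RR^2\times\{0\}\subset\RR^d$, which we identify with $\RR^2$.

\subsection{A curved characteristic speed}

The following lemma is a form of the Motzkin--Taussky theorem \cite{MT}. We include a short proof.

\begin{lemma}\label{lem:curved}
There are a disk $\mathcal C\subset\RR^2$, centered at a point $\xi_*=(1,s_*)$, and smooth maps $\tau:\mathcal C\to\RR$ and $r:\mathcal C\to\RR^n$, such that $|r|=1$, $A(\xi)r(\xi)=\tau(\xi)r(\xi)$, and
\begin{enumerate}[(i)]
\item $\nabla\tau(\xi)\neq\nabla\tau(\xi')$ whenever $\xi,\xi'\in\mathcal C$ are linearly independent;
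\item $\tau$ is strictly convex along every line that does not pass through the origin.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $s_*$ so that $A_1+s_*A_2$ has the largest possible number of distinct eigenvalues. Near $s_*$, the distinct eigenvalues $\lambda_a(s)$ of $A_1+sA_2$ have constant multiplicities $n_a$. They and the orthogonal eigenprojections $E_a(s)$ are therefore smooth. First order perturbation theory gives
\[
n_a\lambda_a'=\tr(E_aA_2),\qquad E_a'=\sum_{b\neq a}\frac{E_bA_2E_a+E_aA_2E_b}{\lambda_a-\lambda_b},
\]
and hence
\begin{equation}\label{eq:second}
n_a\lambda_a''=2\sum_{b\neq a}\frac{|E_bA_2E_a|^2}{\lambda_a-\lambda_b}.
\end{equation}

Call $\lambda_a$ coupled if $E_bA_2E_a\neq0$ at $s_*$ for some $b\neq a$. In that case $\lambda_b$ is coupled too, by symmetry. Since $A_2$ does not commute with $A_1+s_*A_2$, coupled eigenvalues exist. Let $\lambda$ be the largest one. All nonzero terms in \eqref{eq:second} are then positive, so $\lambda''>0$ near $s_*$.

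Set $\tau(\xi)=\xi_1\lambda(s)$ with $s=\xi_2/\xi_1$, and choose a smooth unit eigenvector $r$ near $\xi_*$. Property (i) follows from $\p_2\tau=\lambda'(s)$. Property (ii) follows from $D^2\tau(\xi)(\zeta,\zeta)=\xi_1^{-1}\lambda''(s)(\zeta_2-s\zeta_1)^2$.
\end{proof}

\subsection{Nonresonant progressions}

\begin{lemma}\label{lem:nonres}
For every $N\geq2$ there are linearly independent $\zeta^0,\zeta^1\in\RR^2$ such that the vectors $k_j=\zeta^0+j\zeta^1$, $1\leq j\leq N$, lie in $\mathcal C$ and have the following properties. With $\tau_j=\tau(k_j)$, $r_j=r(k_j)$ and $L_j=A(k_j)-\tau_jI$,
\begin{gather}
|r_j\otimes k_j-r(\xi_*)\otimes\xi_*|\leq1/N,\label{eq:close}\\
mL_j+m'L_l\ \text{ is invertible for all $j\neq l$ and $m,m'\in\ZZ\setminus\{0\}$.}\label{eq:nonres}
\end{gather}
\end{lemma}

\begin{proof}
All requirements except \eqref{eq:nonres} hold on the open set of linearly independent pairs $(\zeta^0,\zeta^1)$ sufficiently close to $(\xi_*,0)$. Fix $j\neq l$ and $m,m'\neq0$. On this open set consider the map
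\[
(\zeta^0,\zeta^1)\mapsto(m\tau_j+m'\tau_l,\ mk_j+m'k_l)\in\RR\times\RR^2 .
\]
We can use $(k_j,k_l)$ as linear coordinates. The range of the differential is then the sum of the tangent planes to the graph of $\tau$ at $k_j$ and at $k_l$. These planes are distinct by Lemma \ref{lem:curved}(i), so the map is a submersion.

The matrix $mL_j+m'L_l$ is singular exactly on the preimage of the set
\[
\{(\lambda,\xi):\det(A(\xi)-\lambda I)=0\}.
\]
This set has measure zero, and hence so does its preimage. There are only countably many conditions, so almost every pair satisfies \eqref{eq:nonres}.
\end{proof}

\subsection{A substitute for Wainger's example}

With $k_j$ as in Lemma \ref{lem:nonres}, define
\[
\varphi_j(t,x)=k_j\cdot x-\tau_jt,\qquad S_\ep=\sum_{j=1}^Ne^{i\varphi_j/\ep}.
\]
This sum plays the role that Wainger's example plays in \cite{KL}. The lower bound below uses the fourth moment argument of Zygmund \cite{Zygmund}.

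\begin{lemma}\label{lem:spread}
Let $1<p<2$, and let $Q\subset\RR^{1+d}$ be bounded, open and nonempty. Then
\[
\limsup_{\ep\to0}\|S_\ep(0,\cdot)\|_{L^p(B_3)}\leq C_{p,d}\,N^{1-\frac1p},\qquad
\liminf_{\ep\to0}\fint_Q|\Img S_\ep|\geq\frac{\sqrt N}4 .
\]
\end{lemma}

\begin{proof}
We have $|S_\ep(0,x)|=|D_N(\zeta^1\cdot x/\ep)|$, where $D_N(\theta)=\sum_{j=1}^Ne^{ij\theta}$. The average of $|S_\ep(0,\cdot)|^p$ over $B_3$ thus converges to $\fint_\TT|D_N|^p$. The first bound follows, since $|D_N(\theta)|\leq\min\{N,\pi/|\theta|\}$ for $|\theta|\leq\pi$.

For the second bound, note that the average over $Q$ of $e^{i\varphi/\ep}$ tends to zero for every nonzero linear function $\varphi$. The vectors $k_j$ are pairwise independent, so $\fint_Q|\Img S_\ep|^2\to N/2$.

Next, $\varphi_j+\varphi_l=\varphi_{j'}+\varphi_{l'}$ means that $j+l=j'+l'$ and $\tau_j+\tau_l=\tau_{j'}+\tau_{l'}$. Since $j\mapsto\tau_j$ is strictly convex, this forces $\{j,l\}=\{j',l'\}$. Hence $\fint_Q|S_\ep|^4\to2N^2-N$. We conclude by applying H\"older's inequality
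\[
\fint|g|\geq\Big(\fint g^2\Big)^{3/2}\Big(\fint g^4\Big)^{-1/2}
\]
to $g=\Img S_\ep$.
\end{proof}

\section{Proof of \texorpdfstring{$BV$}{BV} illposedness}\label{sec:BV}

We keep the notation of Section \ref{sec:disp}. Fix $\chi\in C_c^\infty(B_3)$ with $0\leq\chi\leq1$ and $\chi=1$ on $B_2$. Let $c_*$ exceed the absolute values of the characteristic speeds at $0$, and set
\[
T=1/c_*,\qquad Q=(0,T)\times B_1 .
\]
We study \eqref{eq:CL} on $\RR^d$ with the data
\begin{equation}\label{eq:data}
u_0^\ep(x)=\ep\sigma\chi(x)\sum_{j=1}^Nr_j\cos(k_j\cdot x/\ep).
\end{equation}

\subsection{The profile equations}

Let $\Pi_j$ be the orthogonal projection onto $\ker L_j$, and let
\[
\Gamma(\xi,a)=\frac{d}{ds}\Big|_{s=0}A(sa,\xi).
\]
We define $a_j(t,x,\theta)\in\ker L_j$, for $(x,\theta)\in\RR^d\times\TT$, by
\begin{equation}\label{eq:profile}
\p_ta_j+\Pi_j\Big(\sum_iA_i\p_ia_j+\Gamma(k_j,a_j)\p_\theta a_j\Big)=0,\qquad a_j(0)=\sigma\chi(x)r_j\cos\theta .
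\end{equation}

\begin{lemma}\label{lem:profile}
There are $\sigma_0,C_0>0$, independent of $N$ and $j$, such that for $0<\sigma\leq\sigma_0$ the problem \eqref{eq:profile} has a smooth solution on $[0,T]$. It has compact support in $x$ and mean zero in $\theta$, and
\begin{equation}\label{eq:profile_est}
|\p_\theta a_j+\sigma r_j\sin\theta|\leq C_0\sigma^2\qquad\text{on }Q\times\TT .
\end{equation}
\end{lemma}

\begin{proof}
Differentiating the symmetric matrix $D^2\eta(u)A(u,k_j)$ at $u=0$ in the direction $a$ shows that $D^3\eta(0)[a]\,A(k_j)+\Gamma(k_j,a)$ is symmetric. We multiply by $\Pi_j$ on both sides and use $A(k_j)\Pi_j=\tau_j\Pi_j$. It follows that $\Pi_j\Gamma(k_j,a)\Pi_j$ is symmetric.

Thus \eqref{eq:profile} is a symmetric hyperbolic system on $\ker L_j$, with coefficients bounded independently of $N$ and $j$. Fix an integer $s>\frac{d+1}2+1$. For small $\sigma$ there is a smooth solution on $[0,T]$, compactly supported in $x$, with $\|a_j\|_{H^{s+1}}\lesssim\sigma$.

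Since $A_i(u)=DF_i(u)$, the expression $\Gamma(\xi,a)b$ is symmetric in $a$ and $b$. The nonlinear term in \eqref{eq:profile} is therefore a $\theta$-derivative. Hence the mean of $a_j$ in $\theta$ solves a homogeneous linear symmetric system with zero data, and it vanishes.

Finally, the nonlinear term is $O(\sigma^2)$ in $H^s$. So $a_j$ differs by $O(\sigma^2)$ in $C^1$ from the solution of the linear part of \eqref{eq:profile} with the same data. By finite speed of propagation, that solution equals $\sigma r_j\cos\theta$ on $Q\times\TT$.
\end{proof}

\subsection{Decoupling at high frequency}

The next proposition belongs to weakly nonlinear geometric optics \cite{HMR}. We prove it by the method of Schochet \cite{Schochet} and of Joly, M\'etivier and Rauch \cite{JMR}. The essential point for us is that $T$ and $\sigma_0$ do not depend on $N$.

\begin{proposition}\label{prop:optics}
Fix $N\geq2$ and $0<\sigma\leq\sigma_0$. For all small $\ep$, the solution $u^\ep$ of \eqref{eq:CL} with data \eqref{eq:data} is smooth on $[0,T]\times\RR^d$ and vanishes for $|x|\geq4$. As $\ep\to0$, uniformly on $[0,T]\times\RR^d$,
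\begin{equation}\label{eq:optics}
u^\ep\to0,\qquad\nabla u^\ep-\sum_{j=1}^N(\p_\theta a_j)(t,x,\varphi_j/\ep)\otimes k_j\to0 .
\end{equation}
\end{proposition}

\begin{proof}
Constants in this proof may depend on $N$ and $\sigma$. We look for the solution in the form
\[
u^\ep(t,x)=\ep\,\cU\big(t,x,\zeta^0\cdot x/\ep,\ \zeta^1\cdot x/\ep\big).
\]
It suffices that $\cU(t,x,\theta_0,\theta_1)$ solve, on $\RR^d\times\TT^2$,
\begin{equation}\label{eq:singular}
\mathcal E(\cU):=\p_t\cU+\sum_iA_i(\ep\cU)\cD_i\cU=0,\qquad
\cD_i=\p_i+\ep^{-1}\big(\zeta^0_i\p_{\theta_0}+\zeta^1_i\p_{\theta_1}\big).
\end{equation}
Set
\[
\vartheta_j=\theta_0+j\theta_1-\tau_jt/\ep,\qquad\cV_0=\sum_ja_j(t,x,\vartheta_j).
\]
We prescribe $\cU(0)=\cV_0(0)$, which corresponds to \eqref{eq:data}. Fix an integer $s>\frac{d+2}2+1$. Sobolev norms are now taken on $\RR^d\times\TT^2$. The norms of $\cV_0(t)$ are bounded independently of $\ep$, because $t/\ep$ only translates the angles.

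\step{Step 1: The approximate solution.}

The terms of order $\ep^{-1}$ in $\mathcal E(\cV_0)$ are $\ep^{-1}L_j\p_\theta a_j$, and they vanish. Taylor's formula therefore gives
\begin{equation}\label{eq:residual}
\mathcal E(\cV_0)=\sum_jR_j(t,x,\vartheta_j)+\sum_{j\neq l}R_{jl}(t,x,\vartheta_j,\vartheta_l)+O(\ep)\qquad\text{in }L^\infty_tH^s,
\end{equation}
where
\[
R_j=\p_ta_j+\sum_iA_i\p_ia_j+\Gamma(k_j,a_j)\p_\theta a_j,\qquad
R_{jl}(\theta,\theta')=\Gamma\big(k_l,a_j(\theta)\big)\,\p_\theta a_l(\theta').
\]
These functions are smooth and compactly supported in $x$. We expand them in Fourier series in the angles.

The function $R_j$ has mean zero, and $\Pi_jR_j=0$ by \eqref{eq:profile}. It thus contains only modes $e^{im\vartheta_j}$ with $m\neq0$, and their coefficients lie in the range of $L_j$. The function $R_{jl}$ contains only modes $e^{i(m\vartheta_j+m'\vartheta_l)}$ with $m\neq0$ and $m'\neq0$, for which \eqref{eq:nonres} applies. Moreover, for smooth compactly supported $b(t,x)$,
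\[
\Big(\p_t+\sum_iA_i\cD_i\Big)\big(\ep\,b\,e^{i(m\vartheta_j+m'\vartheta_l)}\big)
=i(mL_j+m'L_l)\,b\,e^{i(m\vartheta_j+m'\vartheta_l)}+O(\ep).
\]
Each individual mode in \eqref{eq:residual} can therefore be cancelled by a corrector of size $\ep$.

Given $\delta>0$, truncate the Fourier series symmetrically so that the discarded part of \eqref{eq:residual} has norm at most $\delta$ in $L^\infty_tH^s$, for every $\ep$. Let $\ep\cZ$ be the real part of the sum of the finitely many correctors for the remaining modes, and put $\cV=\cV_0+\ep\cZ$. The corrector changes the nonlinear terms by $O_\delta(\ep)$. Hence
\begin{equation}\label{eq:approx}
\|\cZ\|_{L^\infty_tH^{s+1}}\leq C_\delta,\qquad\|\mathcal E(\cV)\|_{L^\infty_tH^s}\leq\delta+C_\delta\ep .
\end{equation}
We assume $C_\delta\ep\leq1$, so that $\cV$ is bounded in $L^\infty_tH^{s+1}$ independently of $\delta$ and $\ep$.

\step{Step 2: The energy estimate.}

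The difference $\cW=\cU-\cV$ satisfies
\begin{equation}\label{eq:diff}
\p_t\cW+\sum_iA_i(\ep\cU)\cD_i\cW=-\mathcal E(\cV)-\sum_i\frac{A_i(\ep\cU)-A_i(\ep\cV)}{\ep}\,\ep\cD_i\cV .
\end{equation}
The operators $\ep\cD_i$ have bounded constant coefficients. As long as $\|\cW\|_{H^s}\leq1$, the following bounds thus hold with constants independent of $\delta$ and $\ep$.
\begin{itemize}
\item The last sum in \eqref{eq:diff} is $O(\|\cW\|_{H^s})$ in $H^s$.
\item The matrices $\tilde A_i=\ep^{-1}(A_i(\ep\cU)-A_i)$ are bounded in $H^s$. For a derivative $\p^\kappa$ in $(x,\theta_0,\theta_1)$ of order at most $s$, Moser's commutator estimate gives
\[
\big\|[\p^\kappa,A_i(\ep\cU)]\cD_i\cW\big\|_{L^2}=\big\|[\p^\kappa,\tilde A_i]\,\ep\cD_i\cW\big\|_{L^2}\lesssim\|\cW\|_{H^s}.
\]
\item Both $\ep\cD_i\cU$ and, by \eqref{eq:singular}, $\ep\p_t\cU$ are bounded in $L^\infty$. For the symmetrizer $\Sigma=D^2\eta(\ep\cU)$, it follows that $\p_t\Sigma$ and $\cD_i(\Sigma A_i(\ep\cU))$ are bounded in $L^\infty$.
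\end{itemize}
We apply $\p^\kappa$ to \eqref{eq:diff}, pair with $\Sigma\p^\kappa\cW$, and integrate by parts. The energy $Y=\sum_{|\kappa|\leq s}\int\Sigma\p^\kappa\cW\cdot\p^\kappa\cW$ is comparable to $\|\cW\|_{H^s}^2$ and satisfies
\[
Y'\lesssim Y+\|\mathcal E(\cV)\|_{H^s}^2 .
\]
Since $\cW(0)=-\ep\cZ(0)$, Gronwall's inequality and \eqref{eq:approx} give
\[
\|\cW(t)\|_{H^s}\leq C(\delta+C_\delta\ep)
\]
for $t\leq T$, with $C$ independent of $\delta$ and $\ep$. Choosing first $\delta$ and then $\ep$ small closes the bootstrap, so $\cU$ exists on $[0,T]$. As $\delta$ is arbitrary, $\cU-\cV_0\to0$ in $L^\infty_tH^s$, and hence in $L^\infty_tC^1$.

This proves \eqref{eq:optics}, since $\p_iu^\ep$ is obtained by evaluating $\ep\cD_i\cU$. The statement about the support follows from finite speed of propagation.
\end{proof}

\subsection{Inflation of the variation}

\begin{proposition}\label{prop:inflBV}
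Let $\bar u\in\cO_*$ and $1\leq p<2$. There are $T>0$ and smooth solutions $w^\nu$ on $[0,T]\times\RR^d$, equal to $\bar u$ for $|x|\geq4$, such that $w^\nu\to\bar u$ uniformly and
\[
\|\nabla w^\nu(0)\|_{L^p}\to0,\qquad\int_0^T\!\!\int_{B_1}|\nabla w^\nu|\,dx\,dt\to\infty .
\]
\end{proposition}

\begin{proof}
Since the supports are bounded, we may assume that $p>1$. Fix $q$ with $1-\frac1p<q<\frac12$. Let $\sigma=N^{-q}$, where $N$ is so large that $\sigma\leq\sigma_0$.

By \eqref{eq:data} and \eqref{eq:close},
\[
|\nabla u_0^\ep|\leq\sigma\big(|\xi_*||S_\ep(0,\cdot)|+1\big)+C\ep N\qquad\text{on }B_3 .
\]
Lemma \ref{lem:spread} then gives
\begin{equation}\label{eq:upper}
\limsup_{\ep\to0}\|\nabla u_0^\ep\|_{L^p}\lesssim N^{1-\frac1p-q}.
\end{equation}

For the lower bound, put $e_j=\p_\theta a_j+\sigma r_j\sin\theta$ and
\[
e^\ep=\sum_je_j(t,x,\varphi_j/\ep)\otimes k_j .
\]
Since $|\xi_*|\geq1$, it follows from \eqref{eq:optics} and \eqref{eq:close} that
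\[
|\nabla u^\ep|\geq\sigma|\Img S_\ep|-\sigma-|e^\ep|-o(1)\qquad\text{on }Q .
\]
Each $e_j$ is smooth with mean zero in $\theta$, and $mk_j+m'k_l\neq0$ when $j\neq l$ and $m,m'\neq0$. By Fourier expansion and the Riemann--Lebesgue lemma, the cross terms in $\fint_Q|e^\ep|^2$ tend to zero. Hence \eqref{eq:profile_est} gives
\[
\limsup_{\ep\to0}\fint_Q|e^\ep|^2\leq C^2\sigma^4N,
\]
with $C$ independent of $N$. By Lemma \ref{lem:spread} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:lower}
\liminf_{\ep\to0}\fint_Q|\nabla u^\ep|\geq\Big(\frac14-C\sigma\Big)N^{\frac12-q}-\sigma .
\end{equation}

As $N\to\infty$, the right-hand side of \eqref{eq:upper} tends to zero and that of \eqref{eq:lower} tends to infinity. It remains to choose $\ep$ sufficiently small for each $N$, and to undo the affine change of the unknown.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BV}]
By Proposition \ref{prop:inflBV}, the quantity $\cN(u;Q)=|\nabla_xu|(Q)$ inflates from $W^{1,p}$ at every state in $\cO_*$. The theorem follows from Lemma \ref{lem:baire}.
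\end{proof}

\section{Proof of \texorpdfstring{$L^\infty$}{L-infinity} illposedness}\label{sec:Linfty}

We now consider the Euler system. Let $\alpha=\frac{\gamma-1}2$, and let $c=\rho^\alpha$ be the sound speed. For locally Lipschitz solutions with $\rho>0$, the system \eqref{eq:Euler} is equivalent to
\begin{equation}\label{eq:vc}
\p_tc+v\cdot\nabla c+\alpha c\Div v=0,\qquad\p_tv+v\cdot\nabla v+\alpha^{-1}c\nabla c=0 .
\end{equation}

\subsection{Self-similar flows}

For $t<0$ and small $\ep>0$, we look for solutions of the form
\begin{equation}\label{eq:ansatz}
v=|t|^{-\ep}U(y)\frac x{|x|},\qquad c=|t|^{-\ep}C(y),\qquad y=\frac{|x|}{|t|^{1-\ep}} .
\end{equation}
The equations \eqref{eq:vc} become
\begin{subequations}\label{eq:ode}
\begin{align}
\ep C+\big((1-\ep)y+U\big)C'+\alpha C\Big(U'+(d-1)\frac Uy\Big)&=0,\label{eq:ode1}\\
\ep U+\big((1-\ep)y+U\big)U'+\alpha^{-1}CC'&=0.\label{eq:ode2}
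\end{align}
\end{subequations}
This system is classical, and solutions that cross its sonic point continuously were constructed in \cite{JT,MRRS}. We need estimates that are uniform as $\ep\to0$, so we give a direct construction.

Introduce the variables
\[
W=-\frac Uy,\qquad V=1-\ep-W,\qquad\mu=\Big(\frac{yV}C\Big)^2,\qquad s=\log y,\qquad P=\p_sW .
\]
The sonic point is $\mu=1$. We have $U'=-W-P$. With $h(W)=W(1+\ep/V)$, the equations \eqref{eq:ode} read
\[
V\p_s\log C=\alpha(dW+P)-\ep,\qquad V\p_s\log C=\alpha\mu\,(h(W)+P).
\]
Since $\p_s\log\mu=2(1-P/V-\p_s\log C)$, they are equivalent, for $V>0$ and $\mu>0$, to
\begin{equation}\label{eq:plane}
(1-\mu)\,\p_sW=G(\mu,W),\qquad\p_s\mu=\mu\,H(W,\p_sW),
\end{equation}
where
\[
G(\mu,W)=\frac\ep\alpha-dW+\mu h(W),\qquad H(W,P)=\frac2V\big(1-(1+\alpha d)W-(1+\alpha)P\big).
\]
Away from $\mu=1$ and $V=0$, this is a smooth autonomous system in the plane.

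\subsection{Crossing the sonic point}

Fix $\beta\in(0,1)$ and $\mu_1\in(1,2)$ such that
\begin{equation}\label{eq:beta}
\mu_1(3-2\beta)<d .
\end{equation}
Such a $\mu_1$ exists for every $\beta\in(\frac12,1)$ if $d=2$, and for \emph{every} $\beta\in(0,1)$ if $d\geq3$. Constants in $O(\ep)$ may depend on $d,\gamma,\beta$ and $\mu_1$.

\begin{lemma}\label{lem:sonic}
For small $\ep>0$, the system \eqref{eq:ode} has a Lipschitz solution on an interval $[0,y_1]$, with $y_1=\sqrt{\mu_1}+O(\ep)$, such that
\begin{gather*}
\frac{|U|}y+|C-1|=O(\ep),\qquad\int_0^{y_1}\big(|U'|+|C'|\big)\,dy=O(\ep),\\
|U'|+|C'|\leq2\beta+O(\ep).
\end{gather*}
\end{lemma}

\begin{proof}
For $0\leq W\leq\frac12$ we have $h'(W)=1+O(\ep)$. Since $\mu_1<d$, for each $\mu\in[0,\mu_1]$ the function $G(\mu,\cdot)$ is strictly decreasing on $[0,\frac12]$ and has exactly one zero $\omega(\mu)$ there. The function $\omega$ is positive and increasing, and $\omega=O(\ep)$.

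\step{Step 1: Barriers for the derivative.}

Differentiating the first equation in \eqref{eq:plane} gives the Riccati equation
\begin{equation}\label{eq:riccati}
(1-\mu)\,\p_sP=\Psi,\qquad\Psi=\big(\mu h'(W)-d\big)P+\mu H(W,P)\big(P+h(W)\big).
\end{equation}
Let $P_*=\beta/(1+\alpha)$. Suppose that $0<\mu\leq\mu_1$ and $0<W\leq\omega(\mu_1)$. For small $\ep$,
\begin{equation}\label{eq:Hpos}
1-\beta\leq H\leq3\qquad\text{if }0\leq P\leq P_* .
\end{equation}
Moreover, by \eqref{eq:beta},
\begin{equation}\label{eq:barriers}
\Psi|_{P=0}=\mu Hh>0,\qquad\Psi|_{P=P_*}=P_*\big(\mu(3-2\beta)-d\big)+O(\ep)<0 .
\end{equation}

\step{Step 2: The subsonic branch.}

The point $(\mu,W)=(0,\omega(0))$ is a saddle of \eqref{eq:plane}, with eigenvalues $H_0=H(\omega(0),0)>0$ and $-d$. Follow the branch of its unstable manifold on which $\mu>0$. As $s\to-\infty$,
\[
W-\omega(0)\sim\frac{h(\omega(0))}{d+H_0}\,\mu,\qquad P\sim\frac{H_0\,h(\omega(0))}{d+H_0}\,\mu .
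\]
In particular, $0<P<P_*$ for very negative $s$.

As long as $\mu<1$ and $0<P<P_*$, the function $W$ increases and $G=(1-\mu)P>0$. Therefore $\omega(0)<W<\omega(\mu)$, and Step 1 applies. By \eqref{eq:riccati} and \eqref{eq:barriers}, $P$ can reach neither $0$ nor $P_*$ while $\mu<1$. By \eqref{eq:Hpos}, $\mu$ increases to $1$ at a finite value of $s$. There $G=(1-\mu)P\to0$, so $W\to\omega(1)$.

\step{Step 3: The supersonic branch.}

Now solve \eqref{eq:plane} \emph{backward} in $s$ from the point $(\mu_1,\omega(\mu_1))$. At this point $P=0$, and $\p_sP<0$ because $1-\mu<0$. So $P$ enters the interval $(0,P_*)$ as $s$ decreases.

As long as $\mu>1$ and $0<P<P_*$, both $\mu$ and $W$ decrease in the backward direction, and $G<0$. Therefore $\omega(\mu)<W<\omega(\mu_1)$, and Step 1 applies again. We have reversed both the direction of $s$ and the sign of $1-\mu$, so \eqref{eq:barriers} still keeps $P$ in $(0,P_*)$. As in Step 2, the orbit reaches $(1,\omega(1))$ at a finite value of $s$.

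\step{Step 4: Estimates for the profile.}

We translate the two branches in $s$ so that they meet at $(1,\omega(1))$. This gives a Lipschitz solution of \eqref{eq:plane} on a half-line $s\leq s_1$, with $\mu(s_1)=\mu_1$. A further translation arranges that $y_1=e^{s_1}$ equals $\sqrt{\mu_1}/V(s_1)$. Then $U=-yW$ and $C=yV/\sqrt\mu$ solve \eqref{eq:ode} on $(0,y_1]$, and $C(y_1)=1$.

The function $W$ is positive, increasing, and $O(\ep)$. Hence
\[
|U'|\leq P+O(\ep),\qquad\int_0^{y_1}P\,dy\leq y_1\int_{-\infty}^{s_1}\p_sW\,ds=O(\ep).
\]
By \eqref{eq:ode2}, $(C^2)'=-2\alpha(\ep U+yVU')$. Integrating from $y_1$ gives $C=1+O(\ep)$. Since $y_1<2$, the same identity then gives $|C'|\leq2\alpha P+O(\ep)$. All the stated bounds follow from these estimates and $P\leq P_*$.
\end{proof}

\subsection{Implosion from small data}

\begin{proposition}\label{prop:implosion}
Fix $\beta$ and $\mu_1$ as in \eqref{eq:beta}. For small $\ep>0$ there is a locally Lipschitz solution $(v^\ep,c^\ep)$ of \eqref{eq:vc} on $[-1,0)\times\RR^d$, with $c^\ep>0$, that has the following properties.
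\begin{enumerate}[(i)]
\item $(v^\ep,c^\ep)=(0,1)$ for $|x|\geq13$.
\item $c^\ep(t,0)\to\infty$ as $t\to0^-$.
\item The data $g^\ep=(v^\ep,c^\ep-1)|_{t=-1}$ tend to zero as $\ep\to0$, in $L^\infty$ and in $W^{1,p}$ for every $p<\infty$. Moreover, $\limsup_{\ep\to0}\|\nabla g^\ep\|_{L^\infty}\leq2\beta$.
\end{enumerate}
\end{proposition}

\begin{proof}\hfill

\step{Step 1: Extension to $y>y_1$.}

Let $\delta=\ep/(1-\ep)$, and introduce
\[
z=y^{-1-\delta}=\frac{|t|}{|x|^{1+\delta}},\qquad f(z)=(f_1,f_2)=y^\delta(U,C).
\]
Then \eqref{eq:ansatz} says that the radial velocity and the sound speed are the components of $|x|^{-\delta}f(z)$. The equations \eqref{eq:vc} become
\[
\big(I+(1+\delta)zM(f)\big)f'=-\delta M(f)f+\begin{pmatrix}0\\ \alpha(d-1)f_1f_2\end{pmatrix},\qquad
M(f)=\begin{pmatrix}f_1&f_2/\alpha\\ \alpha f_2&f_1\end{pmatrix}.
\]
When $\delta=0$, the constant $f=(0,1)$ is a solution, and the matrix on the left has determinant $1-z^2$.

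Lemma \ref{lem:sonic} supplies the value of $f$ at $z_1=y_1^{-1-\delta}$. As $\ep\to0$, this value tends to $(0,1)$ and $z_1\to\mu_1^{-1/2}<1$. By smooth dependence on parameters, $f$ extends to a solution on $[0,z_1]$, and $f-(0,1)$ tends to zero there together with all its derivatives.

We have obtained a locally Lipschitz solution $(v,c)$ of the form \eqref{eq:ansatz} on $\{t<0\}$. It satisfies $c>0$ and $c(t,0)=|t|^{-\ep}C(0)\to\infty$ as $t\to0^-$. Since $y_1<2$,
\begin{equation}\label{eq:outer}
(v,c)\to(0,1)\quad\text{in }C^\infty\big([-1,0]\times\{2\leq|x|\leq12\}\big)\quad\text{as }\ep\to0 .
\end{equation}

\step{Step 2: Localization.}

Choose a smooth $\psi$, supported in $\{2<|x|<11\}$, that equals $1$ on $\{3\leq|x|\leq10\}$. Let $(\tilde v,\tilde c)$ solve \eqref{eq:vc} with the data
\[
\big(\psi v,\ 1+\psi(c-1)\big)\qquad\text{at }t=-1 .
\]
By \eqref{eq:outer}, for small $\ep$ this solution is smooth on $[-1,0]\times\RR^d$ and close to $(0,1)$. We use finite speed of propagation with $c_*=2$. It shows that $(\tilde v,\tilde c)=(0,1)$ for $|x|\geq13$, and that $(\tilde v,\tilde c)=(v,c)$ for $5\leq|x|\leq8$.

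Define $(v^\ep,c^\ep)$ to be $(v,c)$ for $|x|\leq8$ and $(\tilde v,\tilde c)$ for $|x|\geq5$. Then (i) and (ii) hold.

At $t=-1$ we have $y=|x|$. On $\{|x|\geq y_1\}$, the data $g^\ep$ tend to zero in $C^1$ by Step 1. On $\{|x|\leq y_1\}$, Lemma \ref{lem:sonic} gives
\[
|g^\ep|=O(\ep),\qquad\|\nabla g^\ep\|_{L^1}=O(\ep),\qquad|\nabla g^\ep|\leq2\beta+O(\ep).
\]
Interpolation between $L^1$ and $L^\infty$ proves (iii).
\end{proof}

\subsection{Proof of Theorem \ref{thm:Linfty}}

\begin{proof}[Proof of Theorem \ref{thm:Linfty}]
Consider a constant state with velocity $\bar v$ and sound speed $\bar c>0$. By scaling and Galilean invariance,
\[
\big(\bar v+\bar c\,v^\ep,\ \bar c\,c^\ep\big)(\bar ct-1,\ x-\bar vt)
\]
solves \eqref{eq:vc} for $0\leq t<1/\bar c$. It equals the constant state for $|x|\geq13+|\bar v|/\bar c$.

Take $\beta=\frac34$ and a sequence $\ep_\nu\to0$. By Proposition \ref{prop:implosion}(ii), we can stop the $\nu$-th solution at a time $T_\nu<1/\bar c$ at which its maximal density exceeds $\nu$. It is a Lipschitz solution on $[0,T_\nu]\times\RR^d$. The change of variables from $(v,c)$ to $(\rho,\rho v)$ is smooth near the constant state. Hence, by Proposition \ref{prop:implosion}(iii), the quantity $\cN(u;Q)=\|\rho\|_{L^\infty(Q)}$ inflates from $W^{1,p}$ at every state in $\cO$, for every $p<\infty$. Lemma \ref{lem:baire} gives the first assertion.

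If $d\geq3$, we instead take $\beta_\nu\to0$, choose $\mu_1$ for each $\beta_\nu$ according to \eqref{eq:beta}, and then choose $\ep_\nu$ sufficiently small. Now the data converge to the constant state in $W^{1,\infty}$, so Lemma \ref{lem:baire} applies with $p=\infty$. Generic data are dense in $\cX_\infty$, and $\cX_\infty$ contains all constant states. This proves the second assertion.
\end{proof}

\end{document}
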